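\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\ac}{\mathcal{A}}
\newcommand{\ab}{\overline{\mathcal{A}}}
\newcommand{\fc}{\mathcal{F}}
\newcommand{\gc}{\mathcal{G}}
\newcommand{\lc}{\mathcal{L}}
\newcommand{\opn}{\operatorname}
\newcommand{\gr}{\opn{gr}}
\newcommand{\Sp}{\opn{Sp}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\LG}{\mathrm{LG}}
\newcommand{\Gr}{\mathrm{Gr}}

\title{On the Kodaira dimension of Ekedahl--Oort strata}
\author{Claude}
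\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the Kodaira dimension of all non-ordinary Ekedahl--Oort strata in the moduli space of principally polarised abelian $g$-folds with level $N$ structure, when the characteristic $p$ exceeds a bound depending only on $g$.
Exactly $2^{g-2}$ of the strata have Kodaira dimension $-\infty$, and all the others of positive dimension are of general type.
For $N\geq 3$ it suffices that $p\geq\max(67,g+3)$.
In particular, the locus of $p$-rank at most $f$ is of general type for every $0<f<g$.
\end{abstract}

\section{Introduction}
\subsection{Overview}
Let $\kk$ be an algebraically closed field of odd characteristic $p$. For $g\geq2$ and $p\nmid N$, let $\ac_{g,N}$ be the coarse moduli space over $\kk$ of principally polarised abelian $g$-folds $A$ with a symplectic level $N$ structure.
The group scheme $A[p]$ is classified by its \emph{final type}, a sequence $\nu=(\nu(1),\ldots,\nu(g))$ with $\nu(i)-\nu(i-1)\in\{0,1\}$, where $\nu(0):=0$.
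The locus $S_\nu\subset\ac_{g,N}$ of final type $\nu$ is an \emph{Ekedahl--Oort stratum}, and has pure dimension $\sum\nu(i)$ \cite{Oort}.
One of the $2^g$ strata is the ordinary locus, which is dense.
We consider the problem of finding the Kodaira dimension of the others.

Over $\CC$, the space $\ac_{g,1}$ is of general type for $g\geq7$ \cite{Tai,Freitag,Mumford}.
Much less is known about subvarieties in characteristic $p$, where there are rational curves at every level \cite{MB81}.
Alexandre \cite{Alexandre} proved that, at neat level and for $p\geq g^2+3g+1$, a smooth subvariety of a toroidal compactification is of log general type if it has codimension less than $g$ and meets the boundary in a normal crossing divisor.
Most strata have larger codimension, and their closures are usually singular.
The strata in the supersingular locus are related to Deligne--Lusztig varieties \cite{Harashita,Hoeve}, whose canonical divisors are studied in \cite{Hansen,GS}.
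For Hilbert modular varieties, Tian and Xiao \cite{TX} describe the strata as $(\PP^1)^r$-bundles over quaternionic Shimura varieties.

Our main result (Theorems \ref{main} and \ref{coarse}) is that, for $p$ large in terms of $g$, every positive-dimensional component of a non-ordinary stratum is of general type unless
\[
\nu(1)=0\quad\text{and}\quad\nu(g)=\nu(g-1)+1,
\]
in which case it is uniruled and has Kodaira dimension $-\infty$.
This holds at every level.
For $N\geq3$ we need only $p\geq\max(67,g+3)$; for $N\leq2$ our bound is not explicit.
We know of no earlier determination of these Kodaira dimensions for general $g$.

The proof follows the pattern of the low-weight cusp form trick \cite{GHS}, with partial Hasse invariants as the source of positivity.
These invariants and the flag spaces carrying them come from \cite{Oort,EvdG,Boxer,GK}; see also \cite{Koskivirta}.
The main step is to show that, with at most one exception, each of their divisors occurs in the log canonical class with a coefficient at least about $p/2$ times its coefficient in the Hodge class.
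For $N\leq 2$ there are also quotient singularities.
We handle them by imposing extra vanishing at the fixed points and showing that the resulting obstruction is small, a technique used for complex modular varieties in \cite{Tai,Dawes}.

\subsection{Structure of the paper}
In \S\ref{EOsec}, we recall the canonical filtration and divide the strata into three types.
In \S\ref{modelsec}, we construct a smooth projective model of each stratum, and in \S\ref{cansec} we calculate and bound its canonical class.
In \S\ref{curvesec}, we find rational curves on the exceptional strata.
We treat the obstruction from the cusps in \S\ref{cuspsec}, and the obstruction from automorphisms in \S\ref{extsec} and \S\ref{obssec}.
The main theorems are proved in \S\ref{GTsec}.

\section{Ekedahl--Oort strata}\label{EOsec}
\subsection{Conventions}
A rational pluricanonical form on a variety $X$ is \emph{regular} if it has no pole along any prime divisor of any normal birational model (cf.\ \cite{Luo}).
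Regular forms make up a graded ring $R(X)$, which is the canonical ring of any smooth projective model.
We put $\kappa(X)=-\infty$ if $R(X)=\kk$, and $\kappa(X)=\opn{trdeg}R(X)-1$ otherwise.
The variety is \emph{of general type} if $\kappa(X)=\dim X$.
Regular forms pull back to regular forms under finite separable extensions of function fields.

Divisor classes are taken in $\opn{Pic}\otimes\QQ$, and $D\geq D'$ means that $D-D'$ is the class of an effective $\QQ$-divisor.
We usually omit pullbacks from the notation.
Until \S\ref{GTsec} we assume $N\geq3$ and write $\ac=\ac_{g,N}$. The strata $S_\nu$ are then smooth.

\subsection{The canonical filtration}
The following facts can be found in \cite{Oort,EvdG}.
For $A\in S_\nu(\kk)$, let $H=H^1_{\mathrm{dR}}(A)$, with its symplectic form, its operators $F$ and $V$, and its Hodge subspace $E=\ker F=\opn{im}V$.
Applying $F$ and $V^{-1}$ repeatedly to $0$ and $H$ produces the \emph{canonical filtration}
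\[
0=C_0\subset C_1\subset\cdots\subset C_{2c}=H.
\]
It is symplectic, that is, $C_j^\perp=C_{2c-j}$, and $C_c=\opn{im}F=\ker V$.
Put $\bar\jmath=2c+1-j$ and $n_j=\dim C_j/C_{j-1}$, so that $n_{\bar\jmath}=n_j$.

The image of $E\cap C_j$ in $C_j/C_{j-1}$ is zero or everything.
Let $P$ be the set of $j$ for which it is everything.
Exactly one of $j,\bar\jmath$ lies in $P$.
We write $P=\{w(1)<\cdots<w(c)\}$ and extend $w$ to a permutation of $\{1,\ldots,2c\}$ commuting with $j\mapsto\bar\jmath$.
If $E_i:=E\cap C_{w(i)}$, then
\begin{equation}\label{canon}
C_{c+i}=V^{-1}(E_i),\qquad n_{c+i}=n_{w(i)}\qquad(1\leq i\leq c).
\end{equation}
The final type satisfies $\nu(\dim C_j)=\dim F(C_j)$ for $j\leq c$ and is linear between these values.
Thus $\nu$ and $(c,P,(n_j))$ determine each other.
The $p$-rank of $A$ is $f=\sum_{j<w(1)}n_j$, and $\nu(g)=\nu(g-1)$ if and only if $c\in P$.

\begin{defn}
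A non-ordinary stratum is of \textbf{type I} if $c\in P$; of \textbf{type II} if $c\notin P$ and $f>0$; and of \textbf{type III} if $c\notin P$ and $f=0$.
\end{defn}

Type III is the exceptional case of the introduction.
From now on, $S$ is a positive-dimensional irreducible component of a non-ordinary stratum $S_\nu$.

\section{Toroidal compactifications}\label{modelsec}
\subsection{The de Rham bundle}
Let $\ab$ be the toroidal compactification of $\ac$ given by a sufficiently fine smooth projective $\opn{GL}_g(\ZZ)$-admissible cone decomposition, chosen independently of $p$ \cite{FC}.
Its boundary $\delta$ has normal crossings.
It carries a semi-abelian scheme $\gc$ with Hodge bundle $E$, and $\lambda:=c_1(E)$ is the pullback of an ample class on the minimal compactification.

The bundle $H$ extends to a symplectic bundle on $\ab$ with a logarithmic connection $\nabla$.
The subbundle $E$ is Lagrangian, and the Kodaira--Spencer map $\opn{Sym}^2E\to\Omega^1_{\ab}(\log\delta)$ is an isomorphism \cite{FC}.
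The horizontal map $V:H\to H^{(p)}$ also extends, with image $E^{(p)}$ and Lagrangian kernel; see \cite{EvdG} and \cite[Theorem 6.2.1]{GK}.

\subsection{A smooth projective model of $S$}
We use a Bott--Samelson construction.
Sort the list $(w(1),\ldots,w(2c))$ into increasing order through permutations $w=w_0,w_1,\ldots,w_l=\opn{id}$, as follows.
Step $t$ exchanges neighbouring entries
\[
b=w_{t-1}(i)>a=w_{t-1}(i+1),\qquad i=i_t\leq c,
\]
and, if $i<c$, also exchanges $\bar a$ and $\bar b$.
The pairs exchanged are those in
\[
I:=\{(a,b)\mid a<b,\ a\notin P,\ b\in P\},
\]
each exactly once, and a given $b\in P$ passes the elements $a$ in increasing order.

A \emph{chain} is a sequence of symplectic flags $\Phi^0,\ldots,\Phi^l$ in $H$ such that $\gr_i\Phi^t$ has rank $n_{w_t(i)}$, and $\Phi^t_i=\Phi^{t-1}_i$ for $i\neq i_t,2c-i_t$.
We say that $\gr_i\Phi^t$ has \emph{label} $w_t(i)$.
Given one of $\Phi^{t-1}$ and $\Phi^t$, the other is determined by a subspace of $\Phi^t_{i_t+1}/\Phi^t_{i_t-1}$, which must be Lagrangian if $i_t=c$.
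So the bundle $\Ch\to\ab$ of chains is a tower of Grassmann and Lagrangian Grassmann bundles over the flag bundle $\Fl$ parametrising $\Phi^l$.
In the same way, $\Phi^0_c$ defines a smooth morphism from $\Ch$ to the Lagrangian Grassmann bundle $\LG$ of $H$.

Let $X\subset\Ch$ be defined by $\Phi^0_c=E$.
On $X$ there is a further symplectic flag $D$, given by
\[
D_{c+i}:=V^{-1}\big((\Phi^0_i)^{(p)}\big)\qquad(0\leq i\leq c).
\]
By \eqref{canon} it has the same ranks as $\Phi^l$.
Let $Z_\nu\subset X$ be the closed subscheme on which $\Phi^l=D$.

\begin{proposition}\label{model}
The scheme $Z_\nu$ is smooth and projective, $\delta$ restricts to a normal crossing divisor on it, and
\begin{equation}\label{tangent}
T_{Z_\nu}(-\log\delta)\cong T_{\Ch/\Fl}|_{Z_\nu}.
\end{equation}
The canonical filtration defines an open immersion $S_\nu\to Z_\nu$.
\end{proposition}
\begin{proof}
Differentiating the universal chain with $\nabla$ gives a map
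\[
\vartheta:T_X(-\log\delta)\to T_{\Ch/\ab}|_X.
\]
It is the identity on $T_{X/\ab}=T_{\Ch/\LG}|_X$, and on the quotients it is dual to the Kodaira--Spencer map.
Hence $\vartheta$ is an isomorphism.
The flag $D$ is horizontal, because $V$ and all Frobenius pullbacks are.
The differential of the equations $\Phi^l=D$ is therefore $\vartheta$ followed by the surjection $T_{\Ch/\ab}\to T_{\Fl/\ab}$.
As this is surjective on logarithmic tangent vectors, $Z_\nu$ is smooth and transverse to all strata of $\delta$, and \eqref{tangent} holds.

Each step contributes $n_an_b$ to $\dim Z_\nu$, or $n_b(n_b+1)/2$ if $a=\bar b$.
Replace each label $j$ by $n_j$ consecutive elements of $\{1,\ldots,2g\}$, and let $P'$ be the subset arising from $P$.
Then $\dim Z_\nu$ is the number of pairs $a<b\leq 2g+1-a$ with $a\notin P'$ and $b\in P'$.
This equals
\[
\sum_{a\leq g,\ a\notin P'}(g+1-a)=\sum_{i=1}^g\nu(i)=\dim S_\nu.
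\]

At a point of $S_\nu$, choose a symplectic splitting $H=\bigoplus H_j$ of $C_\bullet$ with $E=\bigoplus_{j\in P}H_j$, and put $\Phi^t_i=\bigoplus_{j\leq i}H_{w_t(j)}$.
Each of these spaces has the form $E_u+C_a$, with indices depending only on $(t,i)$.
They are thus independent of the splitting and form subbundles over $S_\nu$.
By \eqref{canon} we obtain a section of $Z_\nu\to\ab$ over $S_\nu$.
It is an immersion of smooth schemes of the same dimension, so it is open.
\end{proof}

Let $Z$ be the connected component of $Z_\nu$ containing $S$.
It is a smooth projective model of $S$, and $\lambda$ is big on $Z$.
On $Z$ we write $E_i=\Phi^0_i$ and $\ell_i=c_1(E_i/E_{i-1})$ for $1\leq i\leq c$.

\section{The canonical divisor of $Z$}\label{cansec}
\subsection{Partial Hasse invariants}
Suppose step $t$ exchanges $b$ and $a$ in positions $i\leq c$ and $i+1$.
The natural map $\gr_i\Phi^{t-1}\to\gr_{i+1}\Phi^t$ between the pieces labelled $b$ is an isomorphism over $S$.
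Let $\Delta_{ab}=\Delta_{\bar b\bar a}$ be the divisor of its determinant.
At this step the first Chern class of the piece labelled $b$ increases by $\Delta_{ab}$, and that of the piece labelled $a$ decreases by $\Delta_{ab}$.
The pieces labelled $j$ and $\bar\jmath$ are always dual.

Let $x_j$ and $y_j$ be the first Chern classes of the pieces labelled $j$ in $\Phi^0$ and $\Phi^l=D$, respectively.
Then $x_{w(i)}=\ell_i$ and $y_{c+i}=p\ell_i$ for $1\leq i\leq c$, and
\begin{equation}\label{relation}
y_j-x_j=\sum_{(a,j)\in I}\Delta_{aj}-\sum_{(j,b)\in I}\Delta_{jb}.
\end{equation}
Let $\tau$ be the permutation which maps $\{c+1,\ldots,2c\}$ increasingly onto $P$, and $\{1,\ldots,c\}$ increasingly onto the complement of $P$.
It commutes with $j\mapsto\bar\jmath$, and $y_j=px_{\tau j}$.

A function $\phi:\{1,\ldots,2c\}\to\QQ$ is \emph{odd} if $\phi(\bar\jmath)=-\phi(j)$.
For odd $\phi$, put
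\[
\ell(\phi):=\sum_{i=1}^c\phi(c+i)\,\ell_i,\qquad
\phi_{ab}:=\sum_{k\geq0}\frac{\phi(\tau^kb)-\phi(\tau^ka)}{p^{k+1}}\in\QQ.
\]

\begin{lemma}\label{hasse}
We have $\ell(\phi)=\frac12\sum_{(a,b)\in I}\phi_{ab}\Delta_{ab}$.
\end{lemma}
\begin{proof}
The function $\chi(j)=\sum_{k\geq0}p^{-k-1}\phi(\tau^kj)$ satisfies $p\chi(j)-\chi(\tau j)=\phi(j)$.
Multiply \eqref{relation} by $\chi(j)$ and sum over $j$.
The left side becomes $\sum_j\phi(j)x_{\tau j}=2\ell(\phi)$, and the right side becomes $\sum_I\phi_{ab}\Delta_{ab}$.
\end{proof}

\subsection{A formula for $K_Z$}
Write $[\,\cdot\,]$ for the number which is $1$ if the enclosed statement holds and $0$ otherwise.
Define an odd function $\psi$ and, for $(a,b)\in I$, integers $h_{ab}$ by
\[
\psi(c+i):=\sum_{a<w(i),\ a\notin P}n_a+[w(i)>c],\qquad
h_{ab}:=\sum_{a<j<b}n_j+[a\leq c<b,\ b\neq\bar a].
\]

\begin{proposition}\label{canonical}
We have
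\[
K_Z+\delta=\ell(\psi)+\frac12\sum_{(a,b)\in I}h_{ab}\Delta_{ab}.
\]
\end{proposition}
\begin{proof}
By \eqref{tangent}, $\Omega^1_Z(\log\delta)$ has a filtration with one graded piece for each step.
At step $t$, let $U$ and $U'$ be the pieces of $\Phi^{t-1}$ labelled $b$ and $a$.
If $a\neq\bar b$, the graded piece is $U\otimes U'^\vee$, with first Chern class $n_ac_1(U)+n_bc_1(U'^\vee)$; here $U'^\vee$ is the piece labelled $\bar a$.
If $a=\bar b$, it is $\opn{Sym}^2U$, with first Chern class $(n_b+1)c_1(U)$.
Hence
\[
K_Z+\delta=\sum_{(a,b)\in I}\big(n_a+[a=\bar b]\big)\Big(x_b+\sum_{a'<a,\ a'\notin P}\Delta_{a'b}\Big).
\]
The terms in the $x_b$ add up to $\ell(\psi)$.
The rest is $\sum_I\epsilon_{ab}\Delta_{ab}$, where
\[
\epsilon_{ab}=\sum_{a<j<b,\ j\notin P}\big(n_j+[j=\bar b]\big).
\]
Finally, $\Delta_{ab}=\Delta_{\bar b\bar a}$ and
\[
\epsilon_{ab}+\epsilon_{\bar b\bar a}=\sum_{a<j<b}n_j+[a<\bar b<b]+[a<\bar a<b]=h_{ab}.\qedhere
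\]
\end{proof}

For example, if $g=2$ and $\nu=(1,1)$, then $P=\{2,4\}$ and $K_Z+\delta=\ell_1+3\ell_2+\Delta_{14}$.
By \eqref{relation}, $\Delta_{14}=(p+1)\ell_1+(p-1)\ell_2$.
So $K_Z+\delta=(p+2)\lambda$, in agreement with adjunction for the divisor of the classical Hasse invariant.

\subsection{Bounds for $K_Z+\delta$}
Put
\[
\beta:=\frac{p-1}{2}-\frac{g+1}{p}.
\]
We call $j<2c$ a \emph{break} if $j\in P$ and $j+1\notin P$.
An odd function $\phi$ is \emph{admissible} if $|\phi|\leq1$ and $\phi(j)=\phi(j+1)$ whenever $j$ is neither $c$ nor a break.

\begin{lemma}\label{key}
Let $\phi$ be admissible and $0\leq s<\beta$.
Then $h_{ab}+\psi_{ab}>s\,\phi_{ab}$ for every $(a,b)\in I$ other than $(c,c+1)$.
\end{lemma}
\begin{proof}
By its definition, $\psi$ is non-decreasing and $|\psi|\leq g+1$. Moreover,
\begin{equation}\label{jump}
\psi(j+1)-\psi(j)\geq1\quad\text{if $j\neq c$ and $\tau(j+1)\neq\tau(j)+1$}.
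\end{equation}
Indeed, for $j>c$ there is then an element outside $P$ between $\tau(j)$ and $\tau(j+1)$, and the case $j<c$ follows by symmetry.

Put $(a_k,b_k)=(\tau^ka,\tau^kb)$.
If $(a_k,b_k)=(j,j+1)$ with $j\neq c$, then $a_{k+1}<b_{k+1}$, and these two elements are both in $P$ or both outside $P$.
In particular $(a_{k+1},b_{k+1})$ is neither $(c,c+1)$ nor $(a,b)$.
As $\tau$ has finite order, there is therefore a least $m\geq0$ with $b_m\neq a_m+1$.
The same observation, together with $a\notin P$, shows that $a_k<b_k$ for $k\leq m$, and that $a_k$ is neither $c$ nor a break for $k<m$.

It follows that the terms of $\phi_{ab}$ with $k<m$ vanish, so
\[
\phi_{ab}\leq\frac{2}{p^m(p-1)}.
\]
The terms of $\psi_{ab}$ with $k\leq m$ are non-negative.
If $m=0$ then $h_{ab}\geq1$.
If $m>0$, the term with $k=m-1$ is at least $p^{-m}$, by \eqref{jump}.
In both cases,
\[
h_{ab}+\psi_{ab}\geq\frac1{p^m}-\frac{2g+2}{p^{m+1}(p-1)}=\beta\cdot\frac{2}{p^m(p-1)}.\qedhere
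\]
\end{proof}

Suppose $S$ is of type II.
Then $c+1\in P$, and $P\neq\{c+1,\ldots,2c\}$ because $S$ is not ordinary.
So there is an $e\geq1$ with
\begin{equation}\label{edef}
c+1,\ldots,c+e\in P,\qquad c+e+1\notin P,\qquad e<c.
\end{equation}
Both $c+e$ and $c-e$ are breaks, and in particular $w(1)\leq c-e$.
We define
\[
\Lambda:=\tfrac1p(\ell_1+\cdots+\ell_e)+\ell_{e+1}+\cdots+\ell_c.
\]

\begin{proposition}\label{big}
Let $0\leq s<\beta$ be rational.
\begin{enumerate}
\item If $S$ is of type I, then $K_Z+\delta-s\lambda$ is big.
\item If $S$ is of type II and $p\geq g+3$, then $K_Z+\delta-s\Lambda$ is big.
\item If $S$ is of type II and $p>2g+4$, then $K_Z+\delta-\frac12\lambda$ is big.
\end{enumerate}
\end{proposition}
\begin{proof}
Both $\lambda$ and $\Lambda$ have the form $\ell(\phi)$ with $\phi$ admissible.
By Lemma \ref{hasse}, the big class $\lambda$ is a combination of the $\Delta_{ab}$, so any combination of all of them with positive coefficients is big.
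By Lemma \ref{hasse}, Proposition \ref{canonical} and Lemma \ref{key}, it remains to check the coefficient of $\Delta_{c,c+1}$. (In (3) we have $\beta>\frac12$.)
In type I, the pair $(c,c+1)$ is not in $I$, which proves (1).

In type II we have $\psi(c+1)=f\geq1$, so
\[
\psi_{c,c+1}=2\sum_{k\geq0}\frac{\psi(\tau^k(c+1))}{p^{k+1}}\geq\frac{2(p-g-2)}{p(p-1)}.
\]
If $\ell(\phi)=\Lambda$, then $\phi(c+1)=1/p$ and $\phi(\tau(c+1))=\phi(w(1))=-1$.
The first two terms of $\phi_{c,c+1}$ cancel, and
\[
s\,\phi_{c,c+1}\leq\frac{2s}{p^2(p-1)}<\frac1{p^2}.
\]
This proves (2).
If $\ell(\phi)=\lambda$, then $\frac12\phi_{c,c+1}\leq1/(p-1)$, which proves (3).
\end{proof}

\section{Rational curves on strata of type III}\label{curvesec}
If $G$ is a finite flat subgroup of height one in a semi-abelian scheme $B$, there is a standard exact sequence of bundles of invariant differentials
\begin{equation}\label{colie}
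0\to\omega_G^{(p)}\to\omega_{B/G}\to\omega_B\to\omega_G\to0.
\end{equation}
We apply it to families of the kind introduced by Moret-Bailly \cite{MB81}.

\begin{lemma}\label{curves}
Let $S$ be of type III.
Through every point of $S$ there is a morphism $\PP^1\to Z\setminus\delta$ on which $\deg\ell_1=p$, $\deg\ell_c=-1$ and $\deg\ell_i=0$ for $1<i<c$.
\end{lemma}
\begin{proof}
Here $1,c+1\in P$ and $c,2c\notin P$, so $c\geq2$.
Let $A\in S(\kk)$, let $M=H^1_{\mathrm{cris}}(A)$, and let $M_j\subset M$ be the preimage of $C_j$.
Then $pM_j^\vee=M_{2c-j}$ and, by \eqref{canon},
\begin{equation}\label{lattice}
VM_{c+i}+M_{w(i)-1}=M_{w(i)}\qquad(1\leq i\leq c).
\end{equation}
In particular $VM_{c+1}=M_1$.
The lattices $M^+:=p^{-1}M_1$ and $M^-:=M_{2c-1}$ are dual to each other, and $FM^\pm=M_{c\pm1}$.
All $j\leq 2c-w(c)$ lie in $P$ and $w(c)>c$, so $C_{2c-w(c)}\subset E_{c-1}$.
This says that $M_{2c-w(c)}\subset VM^-$, and by duality
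\begin{equation}\label{Vplus}
VM^+\subset M_{w(c)}.
\end{equation}
Hence $F$ and $V$ both map $M^+$ into $M^-$.

Let $B\to A$ be the isogeny with $H^1_{\mathrm{cris}}(B)=M^+$.
The induced polarisation of $B$ has kernel $\alpha_p^{2n_1}$, since $F$ and $V$ kill $M^+/M^-$.
The maximal isotropic subgroups $G$ of this kernel are parametrised, through their Lie algebras, by a Lagrangian Grassmannian.
The quotients $A'=B/G$ are principally polarised and inherit the level structure.
Their Dieudonn\'e modules are the self-dual lattices $M'$ between $M^-$ and $M^+$.
Restrict this family to a line through the point $A$, so that $\deg\omega_G=1$.

For such an $M'$, put $M'_0=pM'$, $M'_c=FM'$, $M'_{2c}=M'$, and $M'_j=M_j$ for all other $j$.
This gives a symplectic flag $C'_j=M'_j/pM'$ with graded dimensions $n_j$.
As $w(i)\notin\{0,c,2c\}$, the inclusion $VM'_{c+i}\subset M'_{w(i)}$ holds for $i<c$ by \eqref{lattice}, and for $i=c$ by \eqref{Vplus}.
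Given these inclusions, \eqref{lattice} is an open condition, so it holds for all $M'$ near $M$.
It implies that $V^{-1}$ acts on the indices of $C'_\bullet$ as it does on those of $C_\bullet$, and by duality so does $F$.
Thus $C'_\bullet$ is the canonical filtration of $A'$, and $A'\in S_\nu$.
An open part of our line therefore maps to $S$, and the line lifts to $Z\setminus\delta$.

On this open part, $E_1=pM^+/pM'$ is the kernel of $\omega_{A'}\to\omega_B=VM^+/pM^+$.
For $i<c$, the space $E_i=VM_{c+i}/pM'$ is the preimage of a constant subspace of $\omega_B$, which lies in the image of $\omega_{A'}$ for every $M'$.
These descriptions extend over $\PP^1$, and the degrees follow from \eqref{colie}.
\end{proof}

\begin{proposition}\label{negative}
The class $K_Z$ has negative degree on the curves of Lemma \ref{curves}.
\end{proposition}
\begin{proof}
Put $u=w(c)$.
The elements less than $u$ and outside $P$ all lie in the symmetric interval $[\bar u,u]$, so $\psi(2c)=1+\sum_{c<j\leq u}n_j$.
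As $\psi(c+1)=0$, we have $\deg\ell(\psi)=-\psi(2c)$.

The curve meets $S$, so all the $\Delta_{ab}$ have non-negative degree on it.
We have $\deg y_1=\deg x_1=p$, and $\deg y_j=0$ unless $j\in\{1,c,c+1,2c\}$.
By \eqref{relation},
\[
\sum_{a}\deg\Delta_{ab}=[b=u]\qquad\text{for } b\in P\setminus\{c+1\}.
\]
Therefore $\Delta_{ab}=\Delta_{\bar b\bar a}$ has degree zero unless $b,\bar a\in\{c+1,u\}$.

Now apply Proposition \ref{canonical}, noting that $h_{c,c+1}=0$.
If $u=c+1$, we obtain $\deg K_Z=-\psi(2c)<0$.
Otherwise, the only divisors which contribute are $\Delta_{cu}$ and $\Delta_{\bar uu}$.
Their degrees add up to $1$, and their coefficients are
\[
h_{cu}=\psi(2c)-n_u\qquad\text{and}\qquad\tfrac12h_{\bar uu}=\psi(2c)-n_u-1.
\]
Hence $\deg K_Z\leq-n_u$.
\end{proof}

\section{Cusp forms of small slope}\label{cuspsec}
We use Shepherd-Barron's theorem \cite[Theorem 0.1]{SB}: over any field and in any genus, $s$ times the Hodge class minus the boundary is ample on the perfect cone compactification of level one whenever $s>12$.

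\begin{lemma}\label{slope}
Let $\gc'$ be a semi-abelian scheme over the complement of a subset of codimension at least two in $Z$, which is abelian and principally polarised outside $\delta$.
Suppose that along each component of $\delta$ its monodromy pairing is non-zero and divisible by $q$.
Then $s\,c_1(\omega_{\gc'})\geq q\delta$ for all rational $s>12$.
\end{lemma}
\begin{proof}
For some $\mu>0$ there is a Siegel modular form of weight $s\mu$ which vanishes to order at least $\mu$ along the boundary and does not vanish at the generic fibre of $\gc'$.
Its Fourier--Jacobi expansion \cite[Chapter V]{FC} at a cusp of toric rank $r$ involves only quadratic forms $R$ in $r$ variables with minimum at least $\mu$.
Along a component of $\delta$ with monodromy pairing $qQ$, the term of index $R$ vanishes to order at least $q\opn{tr}(RQ)$.
Here $Q$ is integral and positive definite.
As Hermite's constant in dimension $r$ is at most $r$,
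\[
\opn{tr}(RQ)\geq r(\det R\det Q)^{1/r}\geq\min R\geq\mu.
\]
So the form gives a non-zero section of $(\det\omega_{\gc'})^{s\mu}$ vanishing on $q\mu\delta$.
\end{proof}

\begin{proposition}\label{cusps}
We have $s\lambda\geq\delta$ on $Z$ for all rational $s>12/N$.
If $S$ is of type II, then $s\Lambda\geq\delta$ for all rational $s>96/N$.
\end{proposition}
\begin{proof}
The level structure makes the monodromy pairings of $\gc$ divisible by $N$, which gives the first claim.

Let $S$ be of type II.
By \eqref{edef} and $w(1)\leq c$, we have $w(i)\leq c+i-1$ for $i\leq e$.
So $V(E_i)\subset E_{i-1}^{(p)}$ for $i\leq e$, over $S$ and hence over $Z$.
The annihilator of $E_e$ in $\opn{Lie}\gc$ is therefore the Lie algebra of a subgroup $G\subset\gc$ of height one, with $\omega_G=E/E_e$.
By \eqref{colie}, the semi-abelian scheme $B=\gc/G$ has
\[
c_1(\omega_B)=\lambda+(p-1)c_1(E/E_e)=p\Lambda.
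\]

We claim that the monodromy pairings of $B$ are divisible by $pN$.
Let $\mathbb T$ be the toric part of $\gc$ at a generic point of $\delta$.
As $V$ is nilpotent on $E_e$ and bijective on $\omega_{\mathbb T}$, the image of $E_e$ in $\omega_{\mathbb T}$ is zero.
Hence $G\cap\mathbb T=\mathbb T[p]$, and the toric part of $B$ has character group $pX^*(\mathbb T)$.
On the other hand, the Frobenius of $\gc$ factors through $B$ and is an isomorphism on period lattices, so $\gc\to B$ is an isomorphism on period lattices too.
The claim follows from the functoriality of the pairing between periods and characters.

The dual $B^t$ extends to a semi-abelian scheme in codimension one.
By Zarhin's trick, $(B\times B^t)^4$ is principally polarised outside $\delta$, and $\det\omega_{B^t}$ and $\det\omega_B$ agree up to torsion; for both facts see \cite[Chapter IX]{MB85}.
Lemma \ref{slope} now gives $8sp\Lambda\geq pN\delta$ for $s>12$.
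\end{proof}

\section{Extension criteria}\label{extsec}
In this section and the next we take $N=3$ and $\Gamma=\Sp_{2g}(\ZZ/3\ZZ)$, and we assume $p\nmid|\Gamma|$.
The group $\Gamma$ acts on $\ab$ and $Z_\nu$, and $\ac/\Gamma=\ac_{g,1}$.
Let $\Gamma_S$ be the image in $\opn{Aut}(Z)$ of the stabiliser of $S$.
As $p\nmid|\Gamma|$, the image $S_1$ of $S$ in $\ac_{g,1}$ has function field $\kk(Z)^{\Gamma_S}$.
The following is a tame version of Tai's extension criterion \cite{Tai}.

\begin{lemma}\label{extension}
Let $\Theta$ be an effective $\QQ$-divisor on $Z$ with multiplicity at least $|\Gamma|$ at every point of $Z\setminus\delta$ fixed by a non-trivial element of $\Gamma_S$.
If $K_Z-\Theta-|\Gamma|\delta$ is big, then $S_1$ is of general type.
\end{lemma}
\begin{proof}
For a divisorial valuation $v$ of $\kk(Z)$, let $r_v$ be the order of its inertia group in $\Gamma_S$.
Let $R'$ be the graded ring of $m$-canonical forms $\eta$ satisfying $v(\eta)\geq m(r_v-1)$ for all $v$.
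As the ramification is tame, the $\Gamma_S$-invariants of $R'$ are regular forms on $S_1$.
If $r_v>1$, the centre of $v$ on $Z$ is fixed pointwise by a non-trivial element, so $v(\Theta+|\Gamma|\delta)\geq|\Gamma|\geq r_v$.
Hence $R'$ contains all sections of $m(K_Z-\Theta-|\Gamma|\delta)$ for sufficiently divisible $m$, and has transcendence degree $\dim Z+1$.
So does its ring of invariants, over which it is integral.
\end{proof}

\section{Obstruction calculations}\label{obssec}
\subsection{Strata of type I}
\begin{proposition}\label{typeI}
If $S$ is of type I and $p$ is sufficiently large in terms of $g$, then $S_1$ is of general type.
\end{proposition}
\begin{proof}
The minimal compactification of level $3$ is projective over $\ZZ[1/3,\zeta_3]$, with $\lambda$ ample \cite[Chapter V]{FC}.
So there is a weight $a$, depending only on $g$, such that the fixed locus of each $\gamma\in\Gamma$ is the common zero set of modular forms of weight $a$, in every characteristic other than $3$.
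If $\gamma$ does not fix $S$ pointwise, one of these forms is non-zero on $Z$.
Choosing one for each non-trivial element of $\Gamma_S$, we obtain a divisor $\Theta\leq a|\Gamma|^2\lambda$ with the multiplicities required in Lemma \ref{extension}.
By Proposition \ref{cusps}, $\delta\leq5\lambda$.
By Proposition \ref{big}(1), the lemma applies once $\beta>a|\Gamma|^2+5(|\Gamma|+1)$.
\end{proof}

\subsection{Strata of type II}
Here Proposition \ref{big} supplies only a bounded multiple of $\lambda$, so we need a cheaper way of vanishing at the fixed points.
As the flag $D$ is horizontal, it will be enough to impose vanishing along the leaves of a foliation.
The count of conditions is of a kind familiar from the study of algebraic leaves \cite{Bost}.

Fix integers $0\leq r\leq u\leq g$ with $u>0$.
Working over $\ZZ[1/6,\zeta_3]$, let $Y\to\ab$ be the smooth projective bundle of pairs $U_0\subset U$, where $U_0\subset E$ has rank $r$ and $U\subset H$ is isotropic of rank $u$.
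Let $Y'$ be the part of $Y$ above $\ac$, and $Y^\circ\subset Y'$ the dense open set on which $U_0=U\cap E$.
As $Y$ is birational to its image in the Grassmann bundle of $H$, there is an integer $a>0$ such that
\[
\lc:=a\lambda-c_1(U)
\]
is big on $Y_\CC$.

Let $\Gr$ be the Grassmannian of isotropic subspaces of rank $u$ in a fibre of $H$.
Differentiating $U$ with $\nabla$ gives a map from $T_{Y'}$ to the tangent space of $\Gr$ at $U$, which is surjective by the argument of Proposition \ref{model}.
Let $\fc\subset T_{Y'}$ be its kernel.
Over $\CC$ it is integrable, since $\nabla$ is flat.

Polarised quasi-isogenies of $2$-power degree induce isomorphisms of the pairs $(H,E)$.
So the Hecke correspondences at the prime $2$ act on $Y^\circ$ as finite \'etale correspondences.

\begin{lemma}\label{auxiliary}
For each integer $\mu>0$ there is an $m>0$ such that, for all sufficiently large $p$, the class $m\lc$ has a section $\theta$ on $Y_\kk$ with the following properties.
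\begin{enumerate}
\item All derivatives of $\theta$ along $\fc$ of order less than $\mu m$ vanish at every point of $Y'$ fixed by an element of $\Gamma\setminus\{\pm1\}$.
\item The zero set of $\theta$ is $\Gamma$-invariant and contains no non-empty Hecke-stable subset of $Y^\circ(\kk)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first work over $\overline\QQ$.
Let $W$ be a component of the fixed locus of $\gamma\neq\pm1$ in $Y'$.
At a point of $W$, the element $\gamma$ acts on $H$ by a non-scalar automorphism of finite order.
It therefore acts non-trivially on $\Gr$, and hence on the tangent space of $\Gr$ at $U$.
Let $\rho$ be the corank in $\fc|_W$ of the invariant subbundle $\fc\cap T_W$.
Counting non-invariant tangent directions gives
\begin{equation}\label{count}
\rho+\dim W\leq\dim Y-1.
\end{equation}

On an affine open set meeting $W$, trivialise $\lc$ and choose a frame $\partial_1,\partial_2,\ldots$ of $\fc$ in which $\partial_i$ is tangent to $W$ for $i>\rho$.
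As $\fc$ is integrable, derivatives can be reordered modulo derivatives of lower order.
So a section $\theta$ of $m\lc$ satisfies (1) along $W$ as soon as
\[
\partial_1^{\alpha_1}\cdots\partial_\rho^{\alpha_\rho}\theta\,|_W=0\qquad\text{for }\alpha_1+\cdots+\alpha_\rho<\mu m.
\]
There are $O(m^\rho)$ such derivatives, and in fixed affine coordinates each is a polynomial of degree $O(m)$.
By \eqref{count}, we have imposed $O(m^{\dim Y-1})$ linear conditions.
There are finitely many $W$ and $\lc$ is big, so a non-zero $\theta$ satisfying (1) exists for large $m$.
Replace $\theta$ by the product of its $\Gamma$-translates, and $m$ by $|\Gamma|m$.
Then (1) still holds and the zero set is $\Gamma$-invariant.

Next, every Hecke orbit in $Y^\circ(\CC)$ is Zariski dense.
Indeed, $Y^\circ(\CC)$ is a quotient of an open subset of the space of pairs $(E,U)$ in $\CC^{2g}$ with $\dim E\cap U=r$, and this space is a single $\Sp_{2g}(\CC)$-orbit.
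The level $3$ subgroup of $\Sp_{2g}(\ZZ[1/2])$ is dense in $\Sp_{2g}(\RR)$.
A holomorphic section vanishing on a Hecke orbit therefore vanishes on an $\Sp_{2g}(\RR)$-orbit, and so on an open set.

For a Hecke correspondence $h$, let $Y_h\subset Y^\circ$ be the set of points all of whose $h$-translates are zeros of $\theta$.
It is closed, because $h$ is \'etale.
The $Y_h$ have empty intersection, so finitely many of them do.
This last statement, and property (1), persist when we spread $\theta$ out over a ring of algebraic integers and reduce modulo any sufficiently large prime.
\end{proof}

\begin{proposition}\label{typeII}
If $S$ is of type II and $p$ is sufficiently large in terms of $g$, then $S_1$ is of general type.
\end{proposition}
\begin{proof}
With $e$ as in \eqref{edef}, write $c-e=w(i)$.
The bundles $U_0=E_i$ and $U=D_{c-e}$ define a morphism $\iota:Z\to Y_\kk$, for ranks $r,u$ depending only on $\nu$.
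The same rule gives a $\Gamma$-equivariant map $S_\nu\to Y^\circ_\kk$ with Hecke-stable image.
Take $\theta$ and $m$ from Lemma \ref{auxiliary} with $\mu=2|\Gamma|(2a+8)$.

A stratum of positive $p$-rank is irreducible at level one \cite[Theorem 11.5]{EvdG}, so $\Gamma$ permutes the components of $S_\nu$ transitively.
By property (2), $\iota^*\theta\neq0$.
As $D$ is horizontal, $d\iota$ takes values in $\fc$ over $Z\setminus\delta$.
By property (1) and the chain rule, all derivatives of $\iota^*\theta$ of order less than $\mu m$ vanish at the fixed points in Lemma \ref{extension}.
If $p>\mu m$, it follows that $\iota^*\theta$ has multiplicity at least $\mu m$ at these points.
Thus
\[
\Theta:=\frac{|\Gamma|}{\mu m}\opn{div}(\iota^*\theta)
\]
has the required multiplicities.

For large $p$, Propositions \ref{big} and \ref{cusps} give
\[
\lambda\leq2(K_Z+\delta),\qquad p\Lambda\leq4(K_Z+\delta),\qquad 0\leq\delta\leq33\Lambda.
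\]
Since $-c_1(D_{c-e})=p(\ell_{e+1}+\cdots+\ell_c)$, we have
\[
\iota^*\lc=a\lambda+\frac{p}{p-1}(p\Lambda-\lambda)\leq a\lambda+2p\Lambda\leq(2a+8)(K_Z+\delta).
\]
So $\Theta\leq\frac12(K_Z+\delta)$, and
\[
K_Z-\Theta-|\Gamma|\delta\geq\Big(\frac12-\frac{132(|\Gamma|+1)}{p}\Big)(K_Z+\delta).
\]
This is big for large $p$, and Lemma \ref{extension} applies.
All the bounds on $p$ depend only on $\nu$, which takes $2^g$ values.
\end{proof}

\section{General type results}\label{GTsec}
\begin{thm}\label{main}
Let $N\geq3$, and let $S$ be a positive-dimensional irreducible component of a non-ordinary Ekedahl--Oort stratum $S_\nu\subset\ac_{g,N}$.
\begin{enumerate}
\item If $\nu(1)=0$ and $\nu(g)=\nu(g-1)+1$, then $S$ is uniruled and $\kappa(S)=-\infty$.
\item In every other case, $S$ is of general type provided that $p\geq\max(67,g+3)$. If $\nu(1)=0$, it suffices that $p(p-1)>2g+2$.
\end{enumerate}
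\end{thm}
\begin{proof}
In case (1), $S$ is of type III.
By Lemma \ref{curves} and Proposition \ref{negative}, every point of $S$ lies on a rational curve in $Z$ of negative canonical degree.
All pluricanonical forms on $Z$ vanish on these curves, and so are zero.

In case (2), $S$ is of type I or II.
If $p\geq\max(67,g+3)$, then $\beta>(p-3)/2\geq32\geq96/N$.
Choose a rational $s$ with $96/N<s<\beta$.
Put $L=\lambda$ in type I and $L=\Lambda$ in type II.
By Propositions \ref{big} and \ref{cusps},
\[
K_Z=(K_Z+\delta-sL)+(sL-\delta)
\]
is the sum of a big class and an effective class.

If moreover $\nu(1)=0$, then $S$ is of type I and has $p$-rank zero.
The locus of $p$-rank zero in $\ac$ is complete \cite{Oort74}, so $\delta=0$ on $Z$.
By Proposition \ref{big}(1), $K_Z$ is then big as soon as $\beta>0$, that is, when $p(p-1)>2g+2$.
\end{proof}

\begin{thm}\label{coarse}
For each $g\geq2$ there is a constant $p_0(g)$ with the following property.
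Let $p\geq p_0(g)$, let $N\geq1$ be prime to $p$, and let $S$ be a positive-dimensional irreducible component of a non-ordinary stratum $S_\nu\subset\ac_{g,N}$.
If $\nu(1)=0$ and $\nu(g)=\nu(g-1)+1$, then $S$ is uniruled and $\kappa(S)=-\infty$.
Otherwise $S$ is of general type.
\end{thm}
\begin{proof}
By Theorem \ref{main}, we may assume $N\leq2$.
If $p\nmid|\Sp_{2g}(\ZZ/6\ZZ)|$, the components of $S_\nu$ at level $6$ are separable covers of those at level $2$, which are separable covers of those at level $1$.
The claim for type III therefore follows from Theorem \ref{main} at level $6$.
For types I and II, it follows from Propositions \ref{typeI} and \ref{typeII}.
\end{proof}

\begin{cor}
Suppose that $p\geq p_0(g)$, or that $N\geq3$ and $p\geq\max(67,g+3)$.
For $0<f<g$ and $0<a<g$, all components of the locus of $p$-rank at most $f$, and of the locus of $a$-number at least $a$, in $\ac_{g,N}$ are of general type.
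All components of the locus of $p$-rank zero have Kodaira dimension $-\infty$.
\end{cor}
\begin{proof}
By \cite{NO,Oort}, the generic points of these loci have final types $(1,\ldots,f,f,f+1,\ldots,g-1)$, $(1,\ldots,g-a,g-a,\ldots,g-a)$ and $(0,1,\ldots,g-1)$, respectively.
\end{proof}

\end{document}
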